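\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\pr}{\operatorname{Prob}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
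\newcommand{\oG}{\overline{\Gamma}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\reg}{\mathrm{reg}}

\title[Irreducibility and duplicity]{On irreducibility and duplicity for boundary crossed products of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every non-elementary hyperbolic group $\Gamma$, the inclusion $C^*_r(\Gamma)\subseteq\Gamma\ltimes_r C(\partial\Gamma)$ has index at most two away from the regular representation: in every representation that is disjoint from the regular one on $\Gamma$, the weak closure of $C^*_r(\Gamma)$ is the fixed point algebra of an involution of the weak closure of the crossed product. This determines the weak closures of all intermediate $C^*$-algebras in such representations. It also proves the duplicity conjecture of Kuhn and Steger, and extends it from free groups to hyperbolic groups. By the same method, the Koopman representation on the Poisson boundary of any generating random walk on $\Gamma$ with finite first moment is irreducible, as conjectured by Bader and Muchnik.
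\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The inclusion $C^*_r(\Gamma)\subseteq\Gamma\ltimes_r C(X)$ attached to a minimal action is often much tighter than the sizes of the two algebras suggest. Amrutam and Kalantar \cite{AK} used stationary states \cite{HartKal} to show that all its intermediate $C^*$-algebras are simple when $\Gamma$ is $C^*$-simple. In R\o rdam's terminology \cite{Ror}, the inclusion is $C^*$-irreducible. For boundary actions of irreducible lattices in products of rank one groups, Houdayer and Le Bars \cite{HL} have recently listed the intermediate algebras.

Simplicity is a statement about kernels of representations. A finer problem is to determine how the representations of the crossed product decompose on an intermediate algebra, and above all on $C^*_r(\Gamma)$. For actions on boundaries this problem has a long history. Irreducibility on $\Gamma$ was proved for principal series restricted to lattices by Cowling and Steger \cite{CS}, for nearest neighbour random walks on trees by Fig\`a-Talamanca and Steger \cite{FS}, and for Patterson--Sullivan measures by Bader and Muchnik \cite{BM} and Garncarek \cite{Gar}. From the examples known for free groups, Kuhn and Steger \cite{KS} were led to their \emph{duplicity conjecture}: an irreducible representation of $C^*_r(\mathbb F_n)$ extends to $\mathbb F_n\ltimes_r C(\partial\mathbb F_n)$, on the same Hilbert space, in at most two ways. The closest earlier result that we know of is due to Hebisch, Kuhn and Steger \cite{HKS}, who obtain this conclusion under an additional finite trace condition.

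In this paper we solve the problem for all hyperbolic groups, and for all representations outside the regular one. For a unitary representation $\pi$ of $\Gamma$ on $H$, let $H_\reg$ be the largest invariant subspace on which $\pi$ is contained in a multiple of the regular representation $\lambda$. We call $\pi$ \emph{singular} if $H_\reg=0$. Irreducible representations of infinite groups are always singular.

\begin{theorem}\label{main}
Let $\Gamma$ be a non-elementary hyperbolic group, let $\Pi$ be a representation of $\Gamma\ltimes_r C(\partial\Gamma)$, and let $\pi$ be its restriction to $\Gamma$. Put $M=\pi(\Gamma)''$ and $\tM=\Pi(\Gamma\ltimes_r C(\partial\Gamma))''$.
\begin{enumerate}
\item The subspace $H_\reg$ is invariant under $\Pi$.
\item If $\pi$ is singular, then $M$ is the fixed point algebra of an automorphism $\vartheta$ of $\tM$ with $\vartheta^2=\id$.
\end{enumerate}
\end{theorem}

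In particular, the restriction to $\Gamma$ of an irreducible representation of the crossed product is irreducible, or is the sum of two inequivalent irreducible representations, or is contained in a multiple of $\lambda$. For intermediate algebras we get the following.

\begin{cor}\label{main-intermediate}
Let $C^*_r(\Gamma)\subseteq\cB\subseteq\Gamma\ltimes_r C(\partial\Gamma)$ be an intermediate $C^*$-algebra. In the situation of Theorem \ref{main}(2), there is a $\vartheta$-invariant central projection $z\in\tM$ such that
\[
\Pi(\cB)''=\tM z\oplus M(1-z).
\]
Every representation of $\cB$ that is singular on $\Gamma$ generates an injective von Neumann algebra.
\end{cor}

Following \cite{KS}, a \emph{realization} of a representation $(\pi_0,H_0)$ of $C^*_r(\Gamma)$ is a representation $(\Pi,H)$ of the crossed product together with a $\Gamma$-equivariant isometry $\iota:H_0\to H$ whose range is cyclic for $\Pi$. It is \emph{perfect} if $\iota$ is onto. Realizations are counted up to unitary equivalence.

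\begin{theorem}\label{main-duplicity}
Let $\Gamma$ be a non-elementary hyperbolic group, and let $\pi_0$ be an irreducible representation of $C^*_r(\Gamma)$. Exactly one of the following holds.
\begin{enumerate}
\item \emph{(Monotony)} $\pi_0$ has a unique realization, and it is perfect.
\item \emph{(Duplicity)} $\pi_0$ has exactly two perfect realizations $\iota_1,\iota_2$. The other realizations are $\sqrt{s}\,\iota_1\oplus\sqrt{1-s}\,\iota_2$, $0<s<1$.
\item \emph{(Oddity)} $\pi_0$ has a unique realization, and the orthogonal complement of its range carries an irreducible representation of $\Gamma$ inequivalent to $\pi_0$.
\end{enumerate}
Consequently, a pure state on $C^*_r(\Gamma)$ has at most two pure extensions to any intermediate $C^*$-algebra.
\end{theorem}

All three cases occur among the unitary principal series of $\mathrm{SL}_2(\bR)$, restricted to a torsion-free cocompact lattice. Singularity cannot be dropped from Theorem \ref{main}(2), because $\tM$ is always injective and $\lambda(\Gamma)''$ is not. We make no claim about the weak closures of intermediate algebras on $H_\reg$.

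Bader and Muchnik \cite{BM} conjectured that Koopman representations on Poisson boundaries are irreducible. This fails for some solvable groups \cite{BHO}. For hyperbolic groups, \cite{Gar} covers the random walks whose Green metric is hyperbolic and quasi-isometric to a word metric, such as the symmetric finitely supported ones. We need neither symmetry nor any regularity of the harmonic measure.

\begin{theorem}\label{main-Poisson}
Let $\Gamma$ be a non-elementary hyperbolic group. Let $m\in\pr(\Gamma)$ have finite first moment and support generating $\Gamma$ as a semigroup, and let $\nu$ be the $m$-stationary measure on $\partial\Gamma$. Then the Koopman representation of $\Gamma$ on $L^2(\partial\Gamma,\nu)$ is irreducible. Two such representations are equivalent if and only if the stationary measures are equivalent.
\end{theorem}

The usual irreducibility proofs start from precise asymptotics of matrix coefficients, and a general representation offers none. Instead, we let an auxiliary random walk, conditioned on its limit point, define a unital completely positive map $\Phi$ on $\bB(H)$. A Schur multiplier built from the Green metric turns every operator commuting with $\pi(\Gamma)$ into a stationary weight for $\Phi$. We show that a transient vector seen by such a weight produces a square summable coefficient of $\pi$. So in the singular case these weights live on the recurrent part of $\Phi$, where we prove an analogue of the uniqueness of the stationary measure of a recurrent Markov chain. The finite trace condition of \cite{HKS} is the counterpart of positive recurrence, and the main difficulty in Theorem \ref{main} is that the weights may be infinite.

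We close the introduction with some conventions. From now on $\Gamma$ is a non-elementary hyperbolic group, $X=\partial\Gamma$, and $\oG=\Gamma\cup X$. Hilbert spaces are separable. We write a representation $\Pi$ of $\Gamma\ltimes_r C(X)$ as a covariant pair $(\pi,\rho)$, and we put
\[
N=M',\qquad Q=\tM'\subseteq N.
\]
The action on $X$ is amenable, so every covariant pair arises in this way, the crossed product is nuclear, and $\tM$ and $Q$ are injective (see \cite{BO}). We write $\eta\eta^*$ for the operator $\langle\cdot,\eta\rangle\eta$. The letter $C$ denotes constants that may change from line to line.

\section{A Schur multiplier from the Green metric}

In this section we construct the map that turns elements of $N$ into invariant forms. Fix a symmetric, finitely supported, generating $\mu\in\pr(\Gamma)$, with convolution powers $\mu^n$. Its Green function and Green metric are
\[
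G(x,y)=\sum_{n\ge0}\mu^n(x^{-1}y),\qquad d(x,y)=-\log\frac{G(x,y)}{G(e,e)}.
\]
Put $|g|=d(e,g)$ and $(x|y)=\frac12(|x|+|y|-d(x,y))$. We use the following known facts.

\begin{enumerate}
\item[(G1)] The metric $d$ is left invariant and quasi-isometric to a word metric, and it is additive along word geodesics up to a bounded error \cite{Anc,BHM}.
\item[(G2)] The Gromov product extends to a continuous map $\oG\times\oG\to[0,\infty]$, infinite exactly on the diagonal of $X$. For all small $\ep>0$, the function $\delta(x,y)=e^{-\ep(x|y)}$ satisfies the triangle inequality \cite{NS}. We fix such an $\ep\le1/3$.
\item[(G3)] For $\om\in X$, the Martin kernel $g\mapsto e^{2(g|\om)-|g|}$ is a minimal positive $\mu$-harmonic function \cite{Anc}.
\item[(G4)] By Kesten's theorem, the Markov operator $P_\mu$ has norm $\varrho<1$ on $\ell^2(\Gamma)$. Hence $\mu^n(g)\le\varrho^n$, the operator $G=(1-P_\mu)^{-1}$ is bounded, and $\sum_g e^{-2|g|}<\infty$.
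\end{enumerate}

For $x,y\in\oG$ and $g\in\Gamma$, define
\[
u(x,y)=e^{-(x|y)},\qquad c_g(x)=e^{(g|x)-|g|/2}.
\]
Up to a constant, $u^{-2}$ is the Na\"im kernel. The definition of the Gromov product gives
\begin{gather}
u(g^{-1}x,g^{-1}y)=c_g(x)\,u(x,y)\,c_g(y),\label{eq:conformal}\\
c_{gh}(x)=c_g(x)\,c_h(g^{-1}x),\qquad c_g(gx)=e^{|g|/2}u(g^{-1},x).\label{eq:cocycle}
\end{gather}
Redefined to be $0$ on the diagonal, $\delta$ is a compatible metric on $\oG$. Let $\Lip$ be the Banach algebra of Lipschitz functions on $\oG$, normed by the sum of the uniform norm and the Lipschitz constant. Let $\cV$ be the space of functions on $\oG\times X$ of the form
\[
k=\sum_j a_j\otimes b_j,\qquad a_j\in\Lip,\quad b_j\in C(X),\quad \sum_j\|a_j\|_{\Lip}\|b_j\|_\infty<\infty,
\]
normed by the infimum of these sums. It is a unital commutative Banach algebra whose characters are the point evaluations.

\begin{lemma}\label{lem:local}
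If $a\in\Lip$ and $b\in C(X)$ have disjoint supports, then $(a\otimes b)u^r\in\cV$ for every $r\in\bR$.
\end{lemma}

\begin{proof}
Let $O$ and $O'$ be the two supports, and choose $\gamma>0$ with $\delta\ge3\gamma$ on $O\times O'$. Let $\chi$ be the indicator function of $\{g\in\Gamma:\delta(g,O')\ge\gamma\}$. On $\ell^2(\Gamma)$ we have $\chi G-G\chi=G(\chi P_\mu-P_\mu\chi)G$. If $\chi(x)=1$ and $\chi(y)=0$, the $(x,y)$ entry of this identity reads
\[
u(x,y)^{-2}=\sum_{g,h\in\Gamma}\theta_{g,h}\,\delta(x,g)^{-2/\ep}\,\delta(h,y)^{-2/\ep},
\]
where $\theta_{g,h}=G(e,e)\mu(g^{-1}h)(\chi(g)-\chi(h))e^{-|g|-|h|}$. By (G4), $\sum|\theta_{g,h}|<\infty$.

If $\theta_{g,h}\ne0$ then $\delta(g,h)\le Ce^{-\ep|g|}$. So for all but finitely many such pairs, both $\delta(g,O')$ and $\delta(h,O')$ lie in $[\gamma/2,2\gamma]$, and then $\delta(g,O)\ge\gamma$. Since always $\delta(g,\cdot)\ge e^{-\ep|g|}$, there is $\gamma'>0$ such that $\delta(g,O)\ge\gamma'$ and $\delta(h,O')\ge\gamma'$ whenever $\theta_{g,h}\neq0$. By dominated convergence the identity therefore holds on $O\times O'$. Replacing $\delta$ by $\max(\delta,\gamma')$ in the series, we get an element of $\cV$ that equals $u^{-2}$ on $O\times O'$.

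The restrictions to $O\times O'$ of elements of $\cV$ form a quotient Banach algebra, whose characters are the evaluations at points of $O\times O'$. In this algebra $u^{-2}$ has spectrum in $[1,\infty)$, so it contains $u^r$ by holomorphic functional calculus. Now multiply by $a\otimes b$.
\end{proof}

\begin{lemma}\label{lem:global}
The function $u$ belongs to $\cV$.
\end{lemma}

\begin{proof}
By (G1) and (G2) there is an integer $R\ge1$ with the following properties. First, $(x|x')\ge\min\{(x|y),(y|x')\}-R$ on $\oG$. Second, for each $n\geq0$, the sets $\{\om:(g|\om)>n-R\}$ cover $X$ as $g$ runs over $S_n=\{g:n\le|g|\le n+R\}$. Let $(\beta_{n,g})_{g\in S_n}$ be a continuous partition of unity subordinate to this cover. Fix a Lipschitz function $\phi:\bR\to[0,1]$ equal to $0$ on $(-\infty,-3R]$ and to $1$ on $[-2R,\infty)$, and put $\phi_{n,g}(x)=\phi((g|x)-n)$.

Lemma \ref{lem:local} and a fine Lipschitz partition of unity on $\oG$ provide $k=\sum_j a_j\otimes b_j\in\cV$ with $k(x,\om)=u(x,\om)$ whenever $(x|\om)\le8R+1$. Define
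\begin{align*}
\Psi_n(x,\om)&=\sum_{g\in S_n}\phi_{n,g}(x)\beta_{n,g}(\om),\\
U_n(x,\om)&=\sum_{g\in S_n}\frac{\phi_{n,g}(x)}{c_g(x)}\,\frac{\beta_{n,g}(\om)}{c_g(\om)}\,k(g^{-1}x,g^{-1}\om).
\end{align*}
If $(x|\om)\ge n$ and $\beta_{n,g}(\om)\ne0$, then $(g|x)\ge n-2R$. Thus $\Psi_n=1$ where $(x|\om)\ge n$. Similarly, $\Psi_n=0$ where $(x|\om)\le n-4R$. If $n\le(x|\om)\le n+4R+1$ and $\beta_{n,g}(\om)\neq0$, then
\[
(g^{-1}x|g^{-1}\om)=(x|\om)-(g|x)-(g|\om)+|g|\le8R+1,
\]
so $U_n=u$ in this range, by \eqref{eq:conformal}. Hence, pointwise,
\begin{equation}\label{eq:Whitney}
u=(1-\Psi_{4R})k+\sum_{n\ge0}(\Psi_{n+4R}-\Psi_{n+4R+1})U_n.
\end{equation}

The functions $\phi_{n,g}$ and $e^{n/2}\phi_{n,g}/c_g$ are uniformly bounded and have Lipschitz constants at most $Ce^{\ep n}$. Also $\beta_{n,g}/c_g\le Ce^{-n/2}$, and by \eqref{eq:conformal} the map $x\mapsto g^{-1}x$ has Lipschitz constant at most $e^{\ep|g|}$. The elements $g\in S_n$ with $(g|x)\ge n-3R$ lie at bounded distance from each other. So for each $n$ the families $(\phi_{n,g})_g$ and $(\beta_{n,g})_g$ have multiplicity bounded independently of $n$. Now a finite sum $\sum_g\alpha_g\otimes\beta_g$ is the average of $(\sum_g s_g\alpha_g)\otimes(\sum_g s_g\beta_g)$ over all choices of signs $s_g=\pm1$. Applying this to $\Psi_n$, and to the contribution of each $a_j\otimes b_j$ to $U_n$, we find
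\[
\|\Psi_n\|_\cV\le Ce^{\ep n},\qquad\|U_n\|_\cV\le Ce^{(\ep-1)n}.
\]
As $\ep\le1/3$, the series \eqref{eq:Whitney} converges in $\cV$.
\end{proof}

Let $\Pi=(\pi,\rho)$ be a representation on $H$. For $k=\sum_ja_j\otimes b_j\in\cV$ and $T\in\bB(H)$, put $k\cdot T=\sum_j\rho(a_j)T\rho(b_j)$, where $a_j$ is restricted to $X$. This depends only on $k|_{X\times X}$, because $C(X)$ has the approximation property, so that its projective tensor square injects into $C(X\times X)$. Define
\[
\widehat T=u\cdot T,\qquad A_g=\rho(c_g)\pi(g).
\]
By \eqref{eq:cocycle}, $g\mapsto A_g$ is a representation of $\Gamma$ by invertible operators. We call $t\in\bB(H)$ an \emph{invariant form} if $A_g^*tA_g=t$ for all $g\in\Gamma$.

\begin{prop}\label{prop:hat}
The map $T\mapsto\widehat T$ is a $*$-preserving $Q$-bimodule map from $N$ to the invariant forms, and its kernel is $Q$.
\end{prop}

\begin{proof}
The map is $Q$-bimodular by definition, and it preserves adjoints because $u$ is real and symmetric. For $T\in N$, \eqref{eq:conformal} gives $\pi(g)\widehat T\pi(g)^*=\rho(c_g)\widehat T\rho(c_g)$, which is invariance. Since $u$ vanishes on the diagonal of $X$, the map vanishes on $Q$. Conversely, if $a$ and $b$ are as in Lemma \ref{lem:local}, then
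\begin{equation}\label{eq:offdiag}
\rho(a)T\rho(b)=\big((a\otimes b)u^{-1}\big)\cdot\widehat T.
\end{equation}
So if $\widehat T=0$, then $\rho(1_O)T\rho(1_{O'})=0$ for disjoint closed sets $O,O'\subseteq X$, and by regularity for disjoint Borel sets. Hence $T$ commutes with $\rho$.
\end{proof}

\section{Transient vectors and the regular representation}

In this section we introduce the map $\Phi$ and relate its transient part to $H_\reg$. The four-term expansion in the first lemma is in the spirit of the Cotlar identity of Mei and Ricard \cite{MR}.

\begin{lemma}\label{lem:Cotlar}
Let $a_j\in\Lip$ and $\xi_j\in H$ satisfy $\sum_j\|a_j\|_{\Lip}\|\xi_j\|<\infty$. Put $\xi(x)=\sum_ja_j(x)\xi_j$ and $\xi_*=\sum_j\rho(a_j)\xi_j$. If
\[
\sum_{g\in\Gamma}|\langle\pi(g)\xi(g^{-1}),\zeta\rangle|^2\le C\|\zeta\|^2\qquad(\zeta\in H),
\]
then $\xi_*\in H_\reg$.
\end{lemma}

\begin{proof}
Consider the function
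\[
r(g)=\big\langle\pi(g)(\xi_*-\xi(g^{-1})),\,\xi_*-\xi(g)\big\rangle=\sum_{j,l}\langle\rho(f^{j,l}_g)\pi(g)\xi_j,\xi_l\rangle,
\]
where $f_g^{j,l}(\om)=(a_j(g^{-1}\om)-a_j(g^{-1}))\overline{(a_l(\om)-a_l(g))}$. Since $(g^{-1}\om|g^{-1})+(\om|g)=|g|$, we have
\[
\|f_g^{j,l}\|_\infty\le\|a_j\|_{\Lip}\|a_l\|_{\Lip}\,e^{-\ep|g|}.
\]
For $f_g$ in the unit ball of $C(X)$ and scalars $\alpha_g$,
\[
\Big\|\sum_{|g|\le n}\alpha_gf_g\lambda_g\Big\|_{\Gamma\ltimes_rC(X)}\le\Big\|\sum_{|g|\le n}|\alpha_g|\lambda_g\Big\|_{C^*_r(\Gamma)}\le C(1+n)^C\|\alpha\|_2 .
\]
The first inequality is the pointwise domination used in \cite[Lemma 2.1]{AK}, and the second is the rapid decay property of hyperbolic groups \cite{dlH,Jol}. By duality, the $\ell^2$-norm of $r$ on $\{n-1<|g|\le n\}$ is at most $C(1+n)^Ce^{-\ep n}$. So $r\in\ell^2(\Gamma)$. Expanding $r$ gives
\begin{multline*}
\langle\pi(g)\xi_*,\xi_*\rangle=r(g)+\langle\pi(g)\xi(g^{-1}),\xi_*\rangle+\langle\xi_*,\pi(g^{-1})\xi(g)\rangle\\
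-\sum_l\overline{a_l(g)}\,\langle\pi(g)\xi(g^{-1}),\xi_l\rangle,
\end{multline*}
and the last three terms are in $\ell^2(\Gamma)$ by assumption. A square summable positive definite function is a coefficient of $\lambda$ \cite[13.8.6]{Dix}, hence $\xi_*\in H_\reg$.
\end{proof}

Define a normal completely positive map on $\bB(H)$ by
\[
\Phi(Y)=\sum_{g}\mu(g)A_gYA_g^*.
\]
It is a $Q$-bimodule map, and it is unital by (G3). Its $n$-th power is given by the same formula with $\mu^n$ in place of $\mu$.

\begin{lemma}\label{lem:harmonic}
The set of fixed points of $\Phi$ is $Q$.
\end{lemma}

\begin{proof}
Clearly $Q$ is fixed. Let $\Phi(Y)=Y$; we may assume $0\le Y\le1$. Put $Y_g=\pi(g)Y\pi(g)^*$. If $a,b\in C(X)$ have disjoint supports, then for every $n$
\[
\rho(a)Y\rho(b)=\sum_g\mu^n(g)\,\rho(ac_g)Y_g\rho(bc_g).
\]
By hyperbolicity there is $C$ such that each $g$ satisfies $(g|\cdot)\le C$ on at least one of the two supports, and there $c_g^2\le e^{2C-|g|}$. Split the sum accordingly. The Cauchy--Schwarz inequality and $\sum_g\mu^n(g)c_g^2=1$ bound each part by a constant times $(\sum_g\mu^n(g)e^{-|g|})^{1/2}$, which tends to $0$. Thus $Y$ commutes with $\rho$, and so does every $Y_g$.

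Fix $\xi\in H$. Let $0\le\psi_g\le1$ be the density of the measure $f\mapsto\langle\rho(f)Y_g\xi,\xi\rangle$ with respect to $f\mapsto\langle\rho(f)\xi,\xi\rangle$. The function $g\mapsto A_gYA_g^*=\rho(c_g^2)Y_g$ is $\mu$-harmonic. Hence so is $g\mapsto c_g(\om)^2\psi_g(\om)$, for almost every $\om$. By the minimality in (G3), $\psi_g=\psi_e$ almost everywhere. Therefore $Y_g=Y$.
\end{proof}

We now use some potential theory of completely positive maps, in the manner of \cite{FR,GK}. Call $\eta\in H$ \emph{transient} if the partial sums of $\sum_n\Phi^n(\eta\eta^*)$ are bounded. Since $A_g=e^{|g|/2}\pi(g)\rho(u(g^{-1},\cdot))$ by \eqref{eq:cocycle},
\begin{equation}\label{eq:potential}
\sum_{n\geq0}\langle\Phi^n(\eta\eta^*)\zeta,\zeta\rangle=G(e,e)\sum_g\big|\langle\pi(g)\rho(u(g^{-1},\cdot))\eta,\zeta\rangle\big|^2.
\end{equation}
The transient vectors form a $Q$-invariant linear subspace. The projection $p$ onto its orthogonal complement will be called the \emph{recurrent projection}. It lies in $Q'$, and it respects finite direct sums of representations. Note that
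\begin{equation}\label{eq:super}
Y\ge0,\quad\Phi(Y)\le Y\quad\Longrightarrow\quad(Y-\Phi(Y))p=0.
\end{equation}
Indeed, $B=Y-\Phi(Y)$ satisfies $\sum_n\Phi^n(B)\le Y$, so every vector in the range of $B^{1/2}$ is transient.

\begin{theorem}\label{thm:transient}
If $\pi$ is singular, then $\widehat T=p\widehat Tp$ for every $T\in N$.
\end{theorem}

\begin{proof}
Write $u=\sum_ja_j\otimes b_j$ by Lemma \ref{lem:global}, let $\eta$ be transient, and put $\xi_j=T\rho(b_j)\eta$. In the notation of Lemma \ref{lem:Cotlar}, $\xi(x)=T\rho(u(x,\cdot))\eta$ and $\xi_*=\widehat T\eta$. As $T$ commutes with $\pi$, the hypothesis of that lemma follows from \eqref{eq:potential}. So $\widehat T\eta\in H_\reg=0$. Thus $\widehat T=\widehat Tp$, and the same holds for $T^*$.
\end{proof}

The next lemma supplies the cut-offs that will stand in for a finite trace.

\begin{lemma}\label{lem:cutoff}
Let $h\in Q$ be a projection, and let $B\ge0$ be an operator with support $h$. For $0<r<1$ put
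\[
W_r=\sum_{n\ge0}r^n\Phi^n(B),\qquad Y_r=W_r(1+W_r)^{-1}.
\]
Then $r\Phi(Y_r)\le Y_r$, and $Y_rp\to hp$ strongly as $r\to1$.
\end{lemma}

\begin{proof}
The function $s/(1+s)$ is operator monotone, operator concave, and vanishes at $0$. Since $r\Phi(W_r)=W_r-B$, the operator Jensen inequality gives
\[
Y_r-r\Phi(Y_r)\ge(1+W_r-B)^{-1}-(1+W_r)^{-1}\ge(1-Y_r)B(1-Y_r)\geq0.
\]
As $r\to1$, the $Y_r$ increase to a contraction $Y=hYh$ with $Y-\Phi(Y)\ge(1-Y)B(1-Y)$. By \eqref{eq:super}, $B(1-Y)p=0$. Hence $h(1-Y)p=0$, that is, $Yp=hp$.
\end{proof}

\section{Invariant forms on the recurrent subspace}

In this section we prove that invariant forms supported under $p$ normalize corners of $Q$, and we transfer this to $N$. An invariant form $t$ satisfies $tA_g=A_{g^{-1}}^*t$. As $\mu$ is symmetric, $\sum_g\mu(g)A_g^*t^*tA_g=t^*\Phi(1)t=t^*t$. So $t$ defines a stationary weight:
\begin{equation}\label{eq:stationary}
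\Tr(t\,\Phi(Y)\,t^*)=\Tr(tYt^*)\qquad(Y\ge0).
\end{equation}
For finite weights, the next theorem is close to the results of Accardi--Cecchini \cite{AC} and Petz \cite{Petz} on the fixed points of a map and of its dual. Recurrence lets us do without finiteness.

\begin{theorem}\label{thm:normalize}
Let $t$ be a self-adjoint invariant form with support $p_t\le p$. Then $p_t=qp$ for a projection $q\in Q$ such that $Y\mapsto Yp$ is an isomorphism of $qQq$ onto a von Neumann algebra $\cF$ on $p_tH$. The unitaries $w_s=\sgn(t)|t|^{is}$ of $p_tH$ normalize $\cF$ for all $s\in\bR$.
\end{theorem}

\begin{proof}
\emph{Step 1: the algebra $\cF$.} The kernel of $t$ is invariant under each $A_g$, so $p_tA_g=p_tA_gp_t$. Hence $\Phi(1-p_t)\le1-p_t$, and $\Phi^n(p_t)$ increases to a fixed point $q_0$, which is in $Q$ by Lemma \ref{lem:harmonic}. Applying \eqref{eq:super} to each $\Phi^n(1-p_t)$ gives $q_0p=p_t$. Let $z_0$ be the central support of $p\in Q'$. Multiplication by $p$ is an injective $*$-homomorphism on $Qz_0$, so $q=q_0z_0$ is a projection with the stated properties.

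Let $\Phi_t(Y)=p_t\Phi(Y)p_t$ for $Y\in\bB(p_tH)$. Then $\cF=p_tQp_t$ is the set of fixed points of $\Phi_t$. Indeed, $p_t\Phi(Y)p_t=\Phi_t(p_tYp_t)$ for all $Y\in\bB(H)$, so $\cF$ is fixed. Conversely, if $\Phi_t(Y)=Y$, then any weak cluster point of the Ces\`aro means of $\Phi^n(Y)$ lies in $Q$ and compresses to $Y$.

\emph{Step 2: an analytic family of contractions.} We work on $p_tH$, and write $A_g$ also for the compression. Put $w=\sgn(t)$ and $A'_g=wA^*_{g^{-1}}w$. Then
\[
|t|A_g=A'_g|t|,\qquad\sum_g\mu(g)A_gA_g^*=1=\sum_g\mu(g)(A_g')^*A'_g.
\]
By the first relation and the three lines theorem, $A_g(\zeta)=|t|^\zeta A_g|t|^{-\zeta}$ defines a bounded $*$-strongly continuous function on the strip $0\le\re\zeta\le1$, holomorphic inside, with $A_g(1+is)=|t|^{is}A_g'|t|^{-is}$. On Hilbert--Schmidt operators define
\[
\cP_\zeta(\xi)=\sum_g\mu(g)\,A_g(\zeta)\,\xi\,A_g(1-\bar\zeta)^*.
\]
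On the two boundary lines we have
\begin{align*}
\langle\cP_{is}\xi,\xi'\rangle&=\sum_g\mu(g)\langle\xi A_g(1+is)^*,\,A_g(is)^*\xi'\rangle,\\
\langle\cP_{1+is}\xi,\xi'\rangle&=\sum_g\mu(g)\langle A_g(1+is)\xi,\,\xi'A_g(is)\rangle,
\end{align*}
and both are bounded by $\|\xi\|_2\|\xi'\|_2$ by the Cauchy--Schwarz inequality. So every $\cP_\zeta$ is a contraction.

Write $\xi_Y=|t|^{1/2}Y|t|^{1/2}$. For $\zeta=\frac12+is$ we have $A_g(\zeta)|t|^\zeta=|t|^\zeta A_g$ and $A_g(\zeta)^*|t|^\zeta=|t|^\zeta wA_{g^{-1}}w$. Therefore, whenever $\xi_Y$ is Hilbert--Schmidt,
\begin{equation}\label{eq:P}
\cP_{1/2}\,\xi_Y=\xi_{\Phi_t(Y)},\qquad\cP^*_{1/2+is}\,\xi_Y=\xi_{w_s\Phi_t(w_s^*Yw_s)w_s^*}.
\end{equation}

\emph{Step 3: cut-offs of small energy.} Let $h\in qQq$ be a projection, and let $B\geq0$ be a trace class operator with support $h$. Take $Y_r$ from Lemma \ref{lem:cutoff}, and put $Y=p_tY_rp_t$. By \eqref{eq:stationary},
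\[
\Tr(tYt)\le\Tr(tW_rt)=(1-r)^{-1}\Tr(tBt)<\infty .
\]
As $0\le Y\le1$, it follows that $\xi_Y$ is Hilbert--Schmidt. The operator $Z=Y-r\Phi_t(Y)$ is positive and $|t|Y|t|\le t^2$, so
\begin{align*}
\langle(1-\cP_{1/2})\xi_Y,\xi_Y\rangle\le\langle\xi_Z,\xi_Y\rangle&\le\Tr(tZt)\\
&=(1-r)\Tr(tYt)\le\Tr(tBt).
\end{align*}
The function $\zeta\mapsto\re\langle(1-\cP_\zeta)\xi_Y,\xi_Y\rangle$ is non-negative and harmonic in the strip. By Harnack's inequality its value at $\frac12+is$ is at most $C_s\Tr(tBt)$, where $C_s$ depends only on $s$. Any contraction $\cP$ satisfies $\|\xi-\cP^*\xi\|^2\le2\re\langle(1-\cP)\xi,\xi\rangle$. Thus \eqref{eq:P} yields
\[
\Big\||t|^{1/2}\big(Y-w_s\Phi_t(w_s^*Yw_s)w_s^*\big)|t|^{1/2}\Big\|^2\le2C_s\Tr(tBt).
\]
Letting $r\to1$, we get the same inequality with $hp$ in place of $Y$. The left side is then independent of $B$, and we may scale $B$ down to $0$. Hence $w_s^*(hp)w_s$ is fixed by $\Phi_t$. By Step 1, $w_s^*\cF w_s\subseteq\cF$, and equality follows from $w_s^*=w_{-s}$.
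\end{proof}

Given two representations on $H$ and $H'$, we call $t:H\to H'$ an invariant form if it is one as an operator on $H\oplus H'$.

\begin{cor}\label{cor:unique}
Let $\Pi$ and $\Pi'$ be irreducible, with recurrent projections $p$ and $p'$. Any two invariant forms $t_1,t_2:H\to H'$ with $t_i=p't_ip$ are linearly dependent.
\end{cor}

\begin{proof}
Assume $t_1\neq0$, and apply Theorem \ref{thm:normalize} to $\Pi\oplus\Pi'\oplus\Pi'$ and
\[
t=\begin{pmatrix}0&t_1^*&t_2^*\\t_1&0&0\\t_2&0&0\end{pmatrix}.
\]
The support of $t$ is $f_0\oplus f_1$, with $f_0$ acting on $H$ and $f_1$ on $\bC^2\otimes H'$. By irreducibility, $f_0$ is a minimal projection of $\cF$, and $f_1=q_1\otimes p'$ for a projection $q_1\in M_2(\bC)$. Since $\sgn(t)$ exchanges $f_0$ and $f_1$, the projection $f_1$ is minimal too. So $q_1$ has rank one, which is the claim.
\end{proof}

\begin{prop}\label{prop:polar}
Suppose $\pi$ is singular. Let $\bE:N\to Q$ be a conditional expectation, not necessarily normal, and let $T=T^*\in\ker\bE$. There is a projection $q\in Q$ with $T=qTq$ such that the support of $T$ commutes with $qQq$, and the partial isometries $v_s=\sgn(T)|T|^{is}$ satisfy $v_s(qQq)=(qQq)v_s$ for all $s\in\bR$.
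\end{prop}

\begin{proof}
By Theorem \ref{thm:transient} we can apply Theorem \ref{thm:normalize} to $t=\widehat T$. Let $q$ be as there. The bimodule map of Proposition \ref{prop:hat} is injective on $\ker\bE$, so $t=qtq$ implies $T=qTq$. Conjugation by $\sgn(t)$ and by $|t|^{is}$ on $\cF\cong qQq$ defines an involutive automorphism $\tau$ and a one-parameter automorphism group $\sigma_s$ of $qQq$, which commute.

Let $\cD$ be the set of $Y\in qQq$ for which $s\mapsto\sigma_s(Y)$ has an entire extension with $\|\sigma_\zeta(Y)\|\le Ce^{C|\operatorname{Im}\zeta|}$. It is $\sigma$-weakly dense, and invariant under $\tau$ and all $\sigma_\zeta$. For $Y\in\cD$, analytic continuation gives $tY=\tau\sigma_{-i}(Y)t$. By injectivity on $\ker\bE$ again,
\begin{equation}\label{eq:twist}
TY=\tau\sigma_{-i}(Y)\,T.
\end{equation}
Iterating, we see that the holomorphic function
\[
\zeta\mapsto|T|^\zeta Y-\sigma_{-i\zeta}(Y)|T|^\zeta\qquad(\re\zeta>0)
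\]
vanishes at $2,4,6,\dots$. It is bounded by $Ce^{C\re\zeta}$, so it vanishes identically by Carlson's theorem. Letting $\zeta\to is$, we get $|T|^{is}Y=\sigma_s(Y)|T|^{is}$, where $|T|^{is}$ is zero on $\ker T$. For $s=0$ this says that the support of $T$ commutes with $Y$. Comparing the case $\zeta=1$ with \eqref{eq:twist} now gives $\sgn(T)Y=\tau(Y)\sgn(T)$. These identities extend by density to all $Y\in qQq$.
\end{proof}

\section{Proofs of the main results}

In this section we prove the results stated in the introduction. We need two more lemmas, the first of which is the source of the number two.

\begin{lemma}\label{lem:two}
Suppose $\pi$ is singular. Let $\bE:N\to Q$ be a conditional expectation, $z$ a central projection of $Q$, and $v$ a unitary of $zNz$ with $\bE(v)=0$. Then $z$ is central in $N$, and $\operatorname{Ad}v$ is an involutive automorphism of $\tM z$ with fixed point algebra $Mz$.
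\end{lemma}

\begin{proof}
Let $S\in(\ker\bE)z$ and put $L=Sv^*$. Apply Proposition \ref{prop:polar} to the threefold multiple of $\Pi$, the expectation $\id\otimes\bE$, and
\[
T=\begin{pmatrix}0&v^*&S^*\\v&0&0\\S&0&0\end{pmatrix},
\]
with rows and columns indexed by $0,1,2$. The support $P$ of $T$ is the direct sum of $z$ and the projection onto the graph $\{(\xi,L\xi):\xi\in zH\}$. In particular, $P_{11}$ is invertible on $zH$ and $P_{21}=LP_{11}$. Since $P\le q$ commutes with $qM_3(Q)q$, there is $c\in Q'$ with $P_{ij}=q_{ij}c$ for all $i,j$. As $q_{11}z\ge P_{11}$, the element $q_{11}z$ is invertible in $Qz$. Therefore
\[
LP_{11}=q_{21}cz=q_{21}(q_{11}z)^{-1}P_{11},
\]
and so $L\in Q$.

We have shown that $(\ker\bE)z=Qv$. Thus $Nz=Qz+Qv\subseteq zN$, and $z$ is central in $N$. The space $Qv$ is then self-adjoint, which gives $v^2\in Qz$ and $vQ=Qv$. So $\operatorname{Ad}v$ preserves $Qz$ and its commutant $\tM z$, and its square is the identity on $\tM z$. Its fixed points form the commutant of $Qz\cup\{v\}$ on $zH$, which is $Mz$.
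\end{proof}

\begin{lemma}\label{lem:exist}
Suppose $\pi$ is singular, $\Pi$ is equivalent to its own countably infinite multiple, and $N\ne Q$. Then there are $\bE$, $z\ne0$ and $v$ as in Lemma \ref{lem:two}.
\end{lemma}

\begin{proof}
Suppose first that $Q'\cap N$ contains a projection $c$ outside the center $Z(Q)$. Let $z\neq0$ be the product of the central supports of $c$ and $1-c$ in $Q'$. Multiplication by $c$ and multiplication by $1-c$ are both injective on $Qz$. So the algebra $Q(1-z)\oplus Qzc\oplus Qz(1-c)$ has a conditional expectation onto $Q$ sending $zc$ to $z/2$. By injectivity of $Q$, it extends to $\bE:N\to Q$. Take $v=z(2c-1)$.

Now suppose $Q'\cap N=Z(Q)$. Choose any conditional expectation $\bE$ and any non-zero $T=T^*\in\ker\bE$, and let $q$ and $v_s$ be as in Proposition \ref{prop:polar}. The support of $T$ belongs to $(qQq)'\cap qNq=q(Q'\cap N)=qZ(Q)$, so we may assume it equals $q$. Then the $v_s$ are unitaries of $qNq$ normalizing $qQq$. One of them lies outside $Q$, since $T\notin Q$. In $Q\,\overline\otimes\,\bB(\ell^2)$ the projection $q\otimes1$ is equivalent to its central support. Conjugating $v_s\otimes1$ by a partial isometry implementing this equivalence, and using $\Pi\otimes1\cong\Pi$, we find a central projection $z\in Q$ and a unitary $v\in zNz$ that normalizes $Qz$ and is not in $Q$.

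The contraction $f=v^*\bE(v)$ commutes with $Qz$, so $f\in Z(Q)z$. Applying $\bE$ to $\bE(v)=vf$ gives $\bE(v)=\bE(v)f$, so $f$ is a projection. Since $vf\in Q$, we have $f\ne z$, and the central projections $f$ and $vfv^*$ are equivalent in $Q$, hence equal. Thus $v(z-f)$ is a unitary of $(z-f)N(z-f)$ with expectation zero.
\end{proof}

\noindent
{\it Proof of Theorem \ref{main}.}\
(1) Consider the vectors $\xi$ for which $\sum_g|\langle\pi(g)\xi,\zeta\rangle|^2\le C\|\zeta\|^2$ for all $\zeta$. They span a dense subspace of $H_\reg$, because they include the projections of the point masses onto any subrepresentation of $\lambda$ contained in $\pi$. For such $\xi$ and $a\in\Lip$, Lemma \ref{lem:Cotlar} with a single term gives $\rho(a)\xi\in H_\reg$. Lipschitz functions are dense in $C(X)$, so $H_\reg$ is invariant.

(2) Replacing $\Pi$ by its infinite multiple does not change the inclusion $M\subseteq\tM$. Choose a maximal orthogonal family of non-zero projections $z_i\in Z(Q)\cap Z(N)$ such that $Mz_i$ is the fixed point algebra of an involution $\vartheta_i$ of $\tM z_i$. Let $z_\infty=1-\sum_iz_i$. By maximality and Lemmas \ref{lem:two} and \ref{lem:exist}, applied on $z_\infty H$, we have $Nz_\infty=Qz_\infty$. Hence $Mz_\infty=\tM z_\infty$, and we can take $\vartheta=\id\oplus\bigoplus_i\vartheta_i$.\qed\\

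\noindent
{\it Proof of Corollary \ref{main-intermediate}.}\
Put $L=\Pi(\cB)''$. Since $Y+\vartheta(Y)\in M\subseteq L$ for all $Y\in\tM$, the algebra $L$ is $\vartheta$-invariant. Write $L=M\oplus L_-$ and $\tM=M\oplus\tM_-$ for the eigenspace decompositions. The weakly closed span of $L_-L_-$ is an ideal $Mz$ of $M$, and $L_-=zL_-z$. From $\tM_-L_-L_-\subseteq ML_-\subseteq L_-$ we get $\tM_-z=L_-$. Hence $z$ is central in $\tM$, and $L=\tM z\oplus M(1-z)$.

The algebra $M$ is injective, being the range of the conditional expectation $\frac12(\id+\vartheta)$ on $\tM$. So $L$ is injective. Any representation of $\cB$ is contained in the restriction of some $\Pi$. If it is singular on $\Gamma$, then by Theorem \ref{main}(1) we may take $\pi$ singular. The von Neumann algebra it generates is then a direct summand of $L$.\qed\\

\noindent
{\it Proof of Theorem \ref{main-duplicity}.}\
Realizations exist, by extending a vector state of $\pi_0$. Let $\Pi$ be the direct sum of finitely many of them. The invariant subspace $H_\reg$ is orthogonal to the copies of $H_0$, so it vanishes by cyclicity, and Theorem \ref{main}(2) applies. Let $f$ be a minimal projection in the summand of $M$ corresponding to $\pi_0$. By cyclicity, $f$ has central support $1$ in $\tM$. The fixed point algebra of $\vartheta$ on $f\tM f$ is $\bC f$. If $Y\ne0$ and $Y'$ lie in the $(-1)$-eigenspace, then $YY^*$ and $Y^*Y'$ are scalars, so $Y'\in\bC Y$. Thus $\dim f\tM f\le2$.

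If the dimension is $1$, then $\tM$ is a type I factor, and $\vartheta$ is trivial or is conjugation by a non-scalar symmetry. So $\Pi$ is a multiple of an irreducible representation whose restriction to $\Gamma$ is $\pi_0$ or $\pi_0\oplus\pi_1$, with $\pi_1$ irreducible and inequivalent to $\pi_0$. If the dimension is $2$, then $\tM$ is a sum of two type I factors exchanged by $\vartheta$. So $\Pi$ is a sum of multiples of two inequivalent irreducible representations, each of which restricts to $\pi_0$.

The finite family was arbitrary, so at most two irreducible representations occur in all the realizations together. Each contains $\pi_0$ once, and hence, by cyclicity, occurs at most once in any given realization. This is the stated trichotomy.

Finally, the GNS representation of an extension of a vector state of $\pi_0$ is a realization. So the extensions of a pure state to the crossed product form a point or a segment. The extensions to an intermediate algebra form an affine image of this set, and its pure elements are extreme points.\qed\\

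\noindent
{\it Proof of Theorem \ref{main-Poisson}.}\
By \cite{Kai}, $\nu$ is the unique $m$-stationary probability on $X$, it is non-atomic, and $(X,\nu)$ is the Poisson boundary. In particular $\nu$ is ergodic, so the representation $\Pi=(\pi,\rho)$ on $H=L^2(X,\nu)$ has $Q=\bC$. We will also use the following standard fact.
\begin{itemize}
\item[$(*)$] Any $\Gamma$-equivariant unital positive map $\cE:C(X)\to L^\infty(X,\nu)$ is the canonical one.
\end{itemize}
Indeed, $\nu\circ\cE$ is stationary, hence equal to $\nu$, so $f$ and $\cE(f)$ have the same Poisson transform.

\emph{Step 1: $\Phi$ has a normal invariant state.} Let $F(g)$ be the probability that the $m$-random walk started at $e$ visits $g$. By the strong Markov property $\nu\ge F(g)\,g\nu$, so $\pi(g)^*1\ge F(g)^{1/2}$. The function $x\mapsto\int u(x,\om)\,d\nu(\om)$ is continuous and positive on $\oG$, and hence is at least some $\gamma>0$. Therefore
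\[
\langle A_g1,1\rangle=e^{|g|/2}\langle u(g^{-1},\cdot),\pi(g)^*1\rangle\ge\gamma\, e^{|g|/2}F(g)^{1/2}.
\]
Fix $0<\kappa<-\log\varrho$. By (G4), $\sum_{k\le n}\mu^k(g)\ge\frac12e^{-|g|}$ if $n$ is large and $|g|\le\kappa n$. Writing $P_1$ for the projection onto the constants, we obtain
\[
\sum_{k\le n}\Tr(P_1\Phi^k(P_1))\ge\frac{\gamma^2}{2}\sum_{|g|\le\kappa n}F(g).
\]
The $m$-random walk is transient, so the last sum is a fixed positive multiple of the expected time it spends in $\{|g|\le\kappa n\}$. By the first moment assumption and Markov's inequality, this is at least a positive multiple of $n$. So the Ces\`aro means of the orbit of $P_1$ under the predual of $\Phi$ have a non-zero weak$^*$ cluster point $D\ge0$ in the trace class. It is invariant, because $\Phi$ preserves the compact operators. Normalize it so that $\Tr D=1$. By Lemma \ref{lem:harmonic}, for every $Y$ the Ces\`aro means of $\Phi^k(Y)$ converge $\sigma$-weakly to $\Tr(DY)1$.

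\emph{Step 2: invariant forms have kernels of constant phase.} Let $\nu'$ be another measure as in the theorem, possibly equal to $\nu$, and let $t:L^2(\nu)\to L^2(\nu')$ be an invariant form. If $0\le Z\le t^*t$ has finite rank and $\eta\in H$, then $\Tr(Z\Phi^k(\eta\eta^*))\le\|t\eta\|^2$ by \eqref{eq:stationary}. By Step 1, $\Tr(Z)\langle D\eta,\eta\rangle\le\|t\eta\|^2$. Choosing $\eta$ with $D\eta\ne0$, we see that $t$ is Hilbert--Schmidt. For transient $\eta$, the sums
\[
n\|t\eta\|^2=\sum_{k<n}\Tr(t\,\Phi^k(\eta\eta^*)\,t^*)
\]
are then bounded, so $t\eta=0$. The same applies to $t^*$. By Corollary \ref{cor:unique}, the invariant forms span a space of dimension at most one. The $A_g$ are composition operators with positive weights, so the absolute value of the integral kernel of an invariant form defines an invariant form too. Hence every invariant form is a scalar multiple of one with non-negative kernel.

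Call an operator \emph{order preserving} if it maps non-negative functions to non-negative functions. If $T$ is a $\Gamma$-intertwiner and $\widehat T$ has non-negative kernel, then \eqref{eq:offdiag} and regularity show that $1_OT1_{O'}$ is order preserving for all disjoint Borel sets $O,O'\subseteq X$.

\emph{Step 3: irreducibility.} Suppose $P\in N$ is a projection other than $0$ and $1$. The form $\widehat P$ is self-adjoint, so after replacing $P$ by $1-P$ if necessary, it has non-negative kernel. For a finite Borel partition $(O_i)$, the operator $P-\sum_i1_{O_i}P1_{O_i}$ is order preserving. Along the net of such partitions, any weak cluster point of $\sum_i1_{O_i}P1_{O_i}$ is a positive operator commuting with $L^\infty(\nu)$, hence is a non-negative function. So $P$ is order preserving.

Put $\xi_0=P1$. A non-negative function is annihilated by $P$ exactly when it is supported in $\{\xi_0=0\}$. This set is therefore invariant, and it is null since $P\ne0$. The map $\cE(f)=P(f\xi_0)/\xi_0$ is a unital order preserving orthogonal projection on $L^2(\xi_0^2\nu)$, that is, a conditional expectation. By the module property of conditional expectations, $\cE$ does not change if $\xi_0$ is replaced by another strictly positive vector in the range of $P$, such as $\pi(g)\xi_0$. Hence $\cE$ is equivariant. By $(*)$, $P(f\xi_0)=f\xi_0$ for all $f\in C(X)$. So $P=1$, a contradiction.

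\emph{Step 4: equivalence.} Equivalent measures give equivalent representations. Otherwise, by ergodicity, $\nu\perp\nu'$. Suppose $J:L^2(\nu)\to L^2(\nu')$ is a unitary $\Gamma$-intertwiner. The two measures are carried by disjoint Borel sets, so by Step 2 we may multiply $J$ by a phase to make it order preserving. Then $J^*$ is order preserving as well. For $f\in C(X)$ with $0\le f\le1$, both $J^*\rho'(f)J$ and $1-J^*\rho'(f)J$ are order preserving, which forces $J^*\rho'(f)J$ to be a multiplication operator. By $(*)$ it equals $\rho(f)$. Thus $\rho$ and $\rho'$ are unitarily equivalent, contradicting $\nu\perp\nu'$.\qed

\end{document}
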